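\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\id}{\operatorname{id}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\vac}{|\Omega\rangle\langle\Omega|}

\title{Stable uniqueness of the ground state forces a spectral gap and invertibility in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
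\maketitle

\begin{abstract}
We study translation invariant quantum spin systems on $\Z^d$ whose ground state is unique and stays unique under all small perturbations. We prove, for every $d$, that this qualitative property forces a spectral gap and makes the ground state invertible. Conversely, every translation invariant invertible state is the ground state of such a system. The main step shows that a gapped ground state satisfying a Peierls condition is invertible if and only if there is no other superselection sector of positive energy. The results hold with any finite on-site symmetry, including time reversal.
\end{abstract}

\section{Introduction}
The theory of symmetry protected topological (SPT) phases \cite{GW} classifies symmetric Hamiltonians with a unique gapped ground state up to deformation. For spin chains, Ogata \cite{O1} attached an index to every Hamiltonian in this class. This is possible because of a structure theorem: in one dimension the gap implies the split property \cite{H07,Ma}. In higher dimensions the corresponding structure has been assumed rather than derived. The $H^3$-valued index is defined for states connected to a product state \cite{O2}, or more generally for \emph{invertible} states \cite{So}. These are the states that can be disentangled by a local evolution after stacking with a second state \cite{Ki13}. Invertible states are also the objects classified in \cite{KSY,Ku,JST}.

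Which Hamiltonians have invertible ground states? Following Kitaev \cite{Ki13}, one expects them to be the gapped Hamiltonians with no ground state degeneracy and no topological excitations. The known results mostly start from invertibility. It excludes anyons \cite{NO,BGNW} and, for suitable Hamiltonians, implies stability against large distant perturbations \cite{BDDF,CMS}. In the other direction, local circuits have been constructed in two dimensions from axioms on entanglement entropies \cite{KR}, and a gap was recently shown to imply the area law in two dimensions \cite{OA}. The literal statement that a unique gapped ground state is invertible is false, as we show in Section~\ref{sec:ex}.

In this paper we answer the question for translation invariant systems in every dimension. Call a Hamiltonian \emph{stably unique} if it and all its small perturbations have exactly one infinite-volume ground state. The definition mentions no gap, no rate of decay and no entanglement property. We prove that a stably unique Hamiltonian is gapped and that its ground state is invertible. We also prove that every translation invariant invertible state arises in this way. Thus both the gap in the definition of SPT phases and the invertibility assumed in their index theory follow from uniqueness, once uniqueness is required to be stable.

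The gap comes from a variational principle. Given a low-lying excitation, one finds a small perturbation with a ground state close in norm to an equal mixture of that excitation and the vacuum. Such a ground state is not pure, hence not unique. This adapts Israel's construction of phase coexistence \cite{Is}. A level crossing argument then gives a \emph{Peierls condition}, which says that the energy controls the number of defects.

The key new ingredient is a \emph{cooling inequality}: in every translation invariant state, some local jump operator removes energy at a rate proportional to the excess energy density. If this fails, there are metastable states in which the defects cannot be removed. We divide these states by their energy densities and pass to a limit. The limit is similar to the particle weights of \cite{BPS}. It generates a representation of positive energy, and a factorization argument shows that this representation cannot be the vacuum sector. So the absence of other sectors implies a uniform linear estimate.

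Cooling by local jumps is a familiar way to prepare states \cite{VWC,DCL}. We implement it unitarily, and the ancillas that absorb the entropy become an approximate inverse of the ground state. A two-copy argument turns this into an exact inverse with finite-dimensional sites. We use two further tools for which we claim no novelty. One is the rewriting of a gapped Hamiltonian in terms that annihilate its ground state \cite{H06,Ki06}, together with the passage to their absolute values. The other is the spectral flow method for stability of the gap \cite{BHM,BH,BMNS,MZ}.

It follows that stably unique Hamiltonians obey the area law in every dimension, that their phases are the phases of invertible states, and that the index of \cite{O2,So} is defined for all of them when $d=2$. We also obtain a Lieb--Schultz--Mattis theorem for discrete symmetries. Such theorems were proved for chains in \cite{OT} and argued for in higher dimensions in \cite{WPVZ}. Here is a special case.

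\begin{cor}
In any dimension, a translation invariant and time reversal invariant Hamiltonian with half-odd-integer spin per site has arbitrarily small time reversal invariant perturbations with more than one ground state.
\end{cor}

Our proof of invertibility needs translation invariance. We do not know whether the absence of sectors implies the Peierls condition, and we do not compute the group of invertible phases.

Section~\ref{sec:main} states the theorems and reduces them to four propositions. Section~\ref{sec:class} gives the applications. The proofs occupy Sections~\ref{sec:gap}--\ref{sec:conv}, and Section~\ref{sec:ex} contains the example. Locality estimates and the perturbation theory are in the appendices.

\section{Stably unique ground states}\label{sec:main}
A \emph{spin system} is an algebra $\cA=\bigotimes_{x\in\Z^d}\mathrm M_n$, with local subalgebras $\cA_\Lambda$ and translations $\beta_x$. For general background see \cite{BR}. Let $B_r(x)$ be the ball for the maximum norm, $B_r=B_r(0)$, and let $\E_\Lambda$ be the trace preserving conditional expectation onto $\cA_\Lambda$. Put
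\[
\|A\|_{k,x}=\|A\|+\sup_{r\ge0}(1+r)^k\|A-\E_{B_r(x)}A\|,\qquad \|A\|_k=\|A\|_{k,0}.
\]
The elements for which all these norms are finite form a separable Fr\'echet $*$-algebra $\cA_\infty$. The letter $C$ denotes constants that may change from line to line.

An \emph{interaction} is a family $u=(u_x)_{x\in\Z^d}$ of self-adjoint elements with $\|u\|_k:=\sup_x\|u_x\|_{k,x}<\infty$ for all $k$. Bounded finite range interactions are included. We write $[u,A]=\sum_x[u_x,A]$. The derivation $i[u,\cdot]$ generates a dynamics $\tau_t$, with core $\cA_\infty$. We abbreviate ``translation invariant'' to TI. For a single operator $A$ we write $A_x=\beta_x(A)$.

A \emph{locally generated automorphism} (LGA) is the endpoint $\alpha_T$ of a path
\[
\alpha_0=\id,\qquad \tfrac{d}{ds}\alpha_s(A)=\alpha_s(i[u(s),A]),
\]
where the $u_x(s)$ are piecewise continuous in $s$ and $\sup_s\|u(s)\|_k<\infty$ for all $k$. The LGAs form a group.

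\begin{defn}
A pure state $\omega$ on $\cA$ is \emph{invertible} if there are a spin system $\cB$, a state $\omega'$ on $\cB$, a pure product state $\varphi$ on $\cA\otimes\cB$ and an LGA $\alpha$ such that $\omega\otimes\omega'=\varphi\circ\alpha$.
\end{defn}

Fix a finite group $G$, possibly trivial, acting on $\mathrm M_n$ by linear or antilinear $*$-automorphisms. Let $T_g$ be the resulting on-site action on $\cA$. Time reversal is an example with $G=\Z_2$. An operator or interaction is \emph{symmetric} if it is fixed by every $T_g$. A state $\rho$ is symmetric if $\rho(T_gA)=\rho(A)$ for self-adjoint $A$. An LGA is \emph{covariant} if it has a TI generator with $T_gu_x(s)=\pm u_x(s)$, the sign being negative exactly when $T_g$ is antilinear. It then commutes with translations and with the $T_g$.

Let $V\in\cA$ be self-adjoint. A state $\rho$ is a \emph{ground state} of $u+V$ if
\[
\rho\big(A^*([u,A]+[V,A])\big)\ge0,\qquad A\in\cA_\infty .
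\]
Ground states exist and form a face of the state space. A unique ground state is therefore pure, and it has every symmetry of $u+V$.

A perturbation can be small because it is weak at each site, or because it is small in total. We allow both kinds.

\begin{defn}
A TI symmetric interaction $h$ is \emph{stably unique} if there are $k$ and $\varepsilon>0$ with the following property. For every symmetric interaction $v$ with $\|v\|_k\le\varepsilon$ and every symmetric self-adjoint $V\in\cA$ with $\|V\|\le\varepsilon$, the system $h+v+V$ has exactly one ground state.
\end{defn}

For any state $\omega$, an \emph{annihilator} of $\omega$ is an $A\in\cA_\infty$ with $\omega(A^*A)=0$. Now let $\omega$ be a ground state of $u$, with GNS triple $(\cH,\pi_\omega,\Omega)$ and Hamiltonian $H\ge0$. We usually omit $\pi_\omega$, so that $HA\Omega=[u,A]\Omega$. If $S$ is an interaction consisting of annihilators, then
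\[
\sum_x\ip{A\Omega}{S_xA\Omega}=\sum_x\omega(A^*[S_x,A])
\]
converges absolutely for $A\in\cA_\infty$. Inequalities between such sums and $H$ are meant as forms on the core $\cA_\infty\Omega$.

\begin{defn}
\begin{enumerate}
\item The ground state $\omega$ is \emph{gapped}, with gap at least $\gamma>0$, if $H\ge\gamma(1-\vac)$. It is then pure.
\item It satisfies the \emph{Peierls condition} with constants $(k,M)$ if
\begin{equation}\label{peierls}
\pm\sum_xS_x\le M\|S\|_k\,H
\end{equation}
for every interaction $S$ consisting of annihilators of $\omega$.
\item A \emph{positive energy representation} is a unital representation $\pi$ with a self-adjoint operator $L$, bounded below, such that $e^{itL}\pi(A)e^{-itL}=\pi(\tau_tA)$. We say that $u$ has a \emph{single sector} if every such $\pi$ is a multiple of $\pi_\omega$.
\end{enumerate}
\end{defn}

Inequality \eqref{peierls} is the kind of relative bound on which the stability theorems of \cite{BHM,MZ} rest. The single sector condition excludes anyons, domain walls and other topological defects, without any assumption on their shape.

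\begin{thm}\label{main}
Let $d\ge1$ and let $h$ be a TI symmetric interaction. The following are equivalent.
\begin{enumerate}
\item[(i)] $h$ is stably unique.
\item[(ii)] $h$ has a gapped ground state $\omega$ satisfying the Peierls condition, and $h$ has a single sector.
\item[(iii)] $h$ has a gapped ground state $\omega$ satisfying the Peierls condition, and $\omega$ is invertible.
\end{enumerate}
In this case $\omega\otimes\omega'=\varphi\circ\alpha$ with $\omega'$ and $\varphi$ TI and symmetric and $\alpha$ covariant, for a suitable on-site action of $G$ on $\cB$.
\end{thm}

Conditions (ii) and (iii) do not mention $G$. So stability under symmetric perturbations implies stability under all perturbations.

\begin{thm}\label{parent}
A TI symmetric pure state is invertible if and only if it is the ground state of a stably unique interaction.
\end{thm}

Theorem~\ref{main} rests on the next four propositions. They are proved in Sections~\ref{sec:gap}, \ref{sec:inv}, \ref{sec:conv} and Appendix~\ref{app:stab}, respectively.

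\begin{prop}\label{pgap}
In Theorem~\ref{main}, (i) implies (ii).
\end{prop}

\begin{prop}\label{pinv}
Suppose that (ii) holds with $\omega$ TI and symmetric. Then $\omega$ is invertible, with $\omega',\varphi,\alpha$ as in the last sentence of Theorem~\ref{main}.
\end{prop}

\begin{prop}\label{pconv}
Let $u$ be any interaction with a gapped ground state that is invertible and satisfies the Peierls condition. Then $u$ has a single sector.
\end{prop}

\begin{prop}\label{pstab}
For each $k$ there is $p$, depending only on $k$ and $d$, with the following property. Let $M\ge2$ and $\|u\|_p\le M$. Let $\omega$ be a ground state of $u$ with gap at least $1/M$ and Peierls constants $(k,M)$. If $\|v\|_p\le M^{-p}$, there is an LGA $\alpha$ such that $\omega\circ\alpha$ is a ground state of $u+v$, has gap at least $1/(2M)$, and satisfies the Peierls condition. If $u$ and $v$ are TI and symmetric, then $\alpha$ is covariant.
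\end{prop}

We fix some notation for the proofs. For a rapidly decreasing function $g$ put $\tau_g(A)=\int g(t)\tau_t(A)\,dt$ and $\hat g(E)=\int g(t)e^{itE}dt$. By Lemma~\ref{loc}, $\tau_g$ is continuous on $\cA_\infty$. Given $\gamma>0$, choose a real even Schwartz function $f$ with $\hat f(0)=1$ and $\hat f$ supported in $(-\gamma,\gamma)$. Put $W(t)=\operatorname{sgn}(t)\int_{|t|}^\infty f$. Integration by parts gives
\begin{equation}\label{filter}
\tau_f(A)=A+i[u,\tau_W(A)].
\end{equation}
If $\omega$ has gap at least $\gamma$, then $\tau_f(A)\Omega=\omega(A)\Omega$. Hence
\begin{equation}\label{K}
K_x=\tau_f(u_x)-\omega(u_x)
\end{equation}
is an interaction consisting of annihilators. It satisfies $[K,\cdot]=[u,\cdot]$, because $\tau_t$ commutes with its generator. Therefore $H=\sum_xK_x$.

\section{Classification of stably unique Hamiltonians}\label{sec:class}
Let $\mathcal U$ be the set of stably unique interactions on $\cA$. We identify $h$ with $h_0$, so that $\mathcal U$ lies in the real Fr\'echet space of symmetric self-adjoint elements of $\cA_\infty$.

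\begin{cor}
The set $\mathcal U$ is open. Two of its elements lie in the same connected component if and only if their ground states are related by a covariant LGA. There are at most countably many components, and each contains a finite range interaction.
\end{cor}
\begin{proof}
By Proposition~\ref{pstab} and condition (iii), $\mathcal U$ is open and the class of the ground state modulo covariant LGAs is locally constant. Conversely, let $h,h'\in\mathcal U$ have ground states $\omega$ and $\omega\circ\alpha_T$. The path $\alpha_s^{-1}(h_0)$ satisfies (iii) throughout, and it ends at an interaction with the same ground state as $h'$. The segment from there to $h'$ satisfies (iii), because the gap and Peierls inequalities are linear in $H$. The last assertion follows from separability and from $\E_{B_r}h_0\to h_0$.
\end{proof}

For $d=2$ and a unitary on-site representation, Sopenko \cite{So} defines an index in $H^3(G,\mathrm U(1))$ for symmetric invertible states and shows that symmetric LGAs preserve it. That index is therefore defined on all of $\mathcal U$ and is constant on components.

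\begin{cor}
The ground state $\omega$ of a stably unique interaction satisfies $S(\omega|_{\cA_\Lambda})\le C|\partial\Lambda|$ for all finite $\Lambda$. Here $S$ is the von Neumann entropy and $\partial\Lambda$ is the set of bonds leaving $\Lambda$.
\end{cor}
\begin{proof}
It suffices to bound the entropy of $\omega\otimes\omega'=\varphi\circ\alpha$. Write the generator of $\alpha$ as a sum of terms supported in the balls $B_r(x)$, with norms $O(r^{-\infty})$. A term $X$ acting on a factor of dimension $D$ changes the entanglement entropy across a cut at rate at most $C\|X\|\log D$ \cite{VMV}. Only balls meeting both $\Lambda$ and $\Lambda^c$ contribute, and there are at most $(2r+1)^d|\partial\Lambda|$ of these of radius $r$. Sum over $r$, first with the generator restricted to a large box, and let the box grow.
\end{proof}

The action on $\mathrm M_n$ is implemented by a projective representation by unitaries and antiunitaries. Let $c\in H^2(G,\mathrm U(1))$ be its class, with antilinear elements acting on $\mathrm U(1)$ by conjugation. For time reversal, $c\ne0$ exactly when the spin is half-odd-integer.

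\begin{cor}
If $c\neq0$, then $\mathcal U$ is empty, and no TI symmetric pure state is invertible.
\end{cor}
\begin{proof}
By Theorems~\ref{main} and \ref{parent}, either alternative would give $\omega\otimes\omega'=\varphi\circ\alpha$ with $\alpha$ covariant. Truncate the generator at radius $\ell/4$ and place it on the torus $(\Z/\ell)^d$. This gives an automorphism $\alpha_\ell$ and a symmetric pure state $\Psi_\ell=\varphi\circ\alpha_\ell$. On observables in a ball of radius $\ell/10$, both $\alpha^{\pm1}$ and $\alpha_\ell^{\pm1}$ are within $O(\ell^{-\infty})$ of the evolution generated by the terms in the concentric ball of radius $\ell/5$. This follows from Duhamel's formula and Lemma~\ref{loc}.

Hence the product of the two marginals of $\Psi_\ell$ agrees with $\omega\otimes\omega'$ on such balls up to $O(\ell^{-\infty})$. Let $n_x$ be the projection onto the complement of the vector of $\varphi$ at $x$. The product of the marginals gives probability $O(\ell^{-\infty})$ to each of the $\ell^d$ commuting projections $\alpha_\ell^{-1}(n_x)$. So its overlap with $\Psi_\ell$ tends to $1$. This overlap equals $\sum_j\lambda_j^3$, where the $\lambda_j$ are the eigenvalues of the marginal on $\cA$. For large $\ell$ the top eigenvalue is thus simple, and its eigenvector spans a $G$-invariant line. Hence $\ell^dc=0$. Since $|G|c=0$, choosing $\ell$ coprime to $|G|$ gives $c=0$.
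\end{proof}

\section{Proof of Proposition \ref{pgap}}\label{sec:gap}
Let $h$ be stably unique with constants $k,\varepsilon$. For symmetric $V$ with $\|V\|\le\varepsilon$, let $\omega_V$ be the ground state of $h+V$. It is pure and symmetric. Let $\omega$ be the ground state of $h$.

For a positive energy representation $(\pi,L)$ put $E(V)=\inf\spec(L+\pi(V))$. Call a sequence of unit vectors $\xi_j$ \emph{minimizing for $V$} if $\ip{\xi_j}{(L+\pi(V))\xi_j}\to E(V)$. Every weak$^*$ accumulation point of the corresponding states is a ground state of $h+V$. To see this, put $L'=L+\pi(V)-E(V)\ge0$. After applying a spectral projection of $L'$, which changes $\xi_j$ by $o(1)$, we may assume $\|L'\xi_j\|\to0$. Then
\[
\ip{\xi_j}{A^*[L',A]\xi_j}=\ip{A\xi_j}{L'A\xi_j}-\ip{A\xi_j}{AL'\xi_j}\ge-o(1).
\]

Let $e_\omega\in\cA^{**}$ be the support projection of $\omega$.

\begin{lem}\label{ekeland}
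Let $(\pi_1,L_1)$ be a positive energy representation with $L_1\ge0$. Let $\xi$ be a unit vector whose state $\rho_1$ satisfies $\rho_1(e_\omega)=0$. Then $\ip{\xi}{L_1\xi}>\varepsilon$.
\end{lem}
\begin{proof}
Suppose not. Take $\pi=\pi_\omega\oplus\pi_1$ and $L=H\oplus L_1$, so that $E(0)=0$. The vector $(\Omega\oplus\xi)/\sqrt2$ has energy at most $\varepsilon/2$, and its state is $\rho=(\omega+\rho_1)/2$. On the Banach space of symmetric self-adjoint elements of $\cA$, consider the continuous function $F(V)=\rho(V)-E(V)$. It satisfies $F\ge-\varepsilon/2$ and $F(0)=0$. Ekeland's variational principle \cite{Ek} gives a symmetric $V$ with $\|V\|\le\varepsilon$ such that
\[
F(V+tX)\ge F(V)-\tfrac12t\|X\|
\]
for all $t>0$ and all symmetric self-adjoint $X$.

Choose a unit vector $\xi_t$ whose energy for $L+\pi(V+tX)$ is within $t^2$ of the infimum. Then
\[
E(V+tX)\ge E(V)+t\ip{\xi_t}{X\xi_t}-t^2 .
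\]
As $t\to0$ the $\xi_t$ are minimizing for $V$, so $\ip{\xi_t}{X\xi_t}\to\omega_V(X)$. Hence $\omega_V(X)\le\rho(X)+\frac12\|X\|$. Apply this to $\pm X$. Since $\omega_V$ is symmetric, the $G$-average $\bar\rho=(\omega+\bar\rho_1)/2$ of $\rho$ satisfies
\[
\|\bar\rho-\omega_V\|\le\tfrac12 .
\]

On the other hand, $\bar\rho_1(e_\omega)=0$ because $\omega$ is symmetric. The support $q$ of the pure state $\omega_V$ is a minimal projection in $\cA^{**}$. Thus $\|eqe\|=\|qeq\|=\omega_V(e)$ for every projection $e$. It follows that $\omega(q)\le\omega_V(e_\omega)$ and $\bar\rho_1(q)\le\omega_V(1-e_\omega)$, so $\bar\rho(q)\le\frac12$. Testing on $2q-1$ gives $\|\bar\rho-\omega_V\|\ge1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pgap}]
Apply the lemma to $(\pi_\omega,H)$ and $\xi\perp\Omega$. This shows that $\omega$ has gap at least $\varepsilon$.

Let $(\pi,L)$ be any positive energy representation. The central support of $\omega$ is $\tau$-invariant, so the part of $\pi$ disjoint from $\pi_\omega$ reduces $L$. If that part were nonzero, we could shift $L$ on it to have infimum $0$, contradicting the lemma. So $h$ has a single sector.

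For the Peierls condition, first let $S$ be a symmetric interaction of annihilators with $\|S\|_k\le\varepsilon$ and finitely many nonzero terms. Put $V=\sum_xS_x$. Since $V\Omega=0$, the subspace $\Omega^\perp$ reduces $H-tV$. The infimum $m(t)$ of $H-tV$ on $\Omega^\perp$ is continuous in $t$, and $m(0)\ge\varepsilon$.

Suppose $m(1)<0$, and choose $t\in(0,1)$ with $m(t)=0$. Then $H-tV\ge0$, so $\omega$ is a ground state of $h-tS$. There is also a minimizing sequence $\xi_j\perp\Omega$, and it satisfies
\[
t\ip{\xi_j}{V\xi_j}=\ip{\xi_j}{H\xi_j}-o(1)\ge\varepsilon-o(1).
\]
It accumulates at a ground state $\rho$ of $h-tS$ with $\rho(V)>0=\omega(V)$. This contradicts uniqueness. Hence $V\le H$.

For a general interaction $S$ of annihilators we have $\pm S_x\le S_x':=\sum_gT_g|S_x|$. By Lemma~\ref{root}, the $S'_x$ are symmetric annihilators with $\|S'\|_k\le C\|S\|_{2k}$. Applying the previous paragraph to rescaled finite subfamilies of $S'$ gives \eqref{peierls} with index $2k$.
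\end{proof}

\section{Proof of Proposition \ref{pinv}}\label{sec:inv}
For a TI state $\sigma$ let $e(\sigma)=\sigma(h_0)-\omega(h_0)$ be its excess energy density. The first lemma uses neither symmetry nor the single sector condition.

\begin{lem}\label{dens}
Let $h$ be TI, and let $\omega$ be a TI gapped ground state with Peierls constants $(k,M)$. For every TI state $\sigma$ we have $e(\sigma\circ\tau_t)=e(\sigma)=\sigma(K_0)$, and
\begin{equation}\label{dom}
|\sigma(S)|\le M\|S\|_k\,e(\sigma)
\end{equation}
for all self-adjoint annihilators $S$. Moreover, $e(\sigma)>0$ unless $\sigma=\omega$.
\end{lem}
\begin{proof}
Translation invariance gives $\sigma([h_x,h_0])=-\sigma([h_{-x},h_0])$, so $\sigma([h,h_0])=0$ for every TI state. Thus $e$ is conserved, and $e(\sigma)=\sigma(K_0)$ by \eqref{K}.

For a cube $\Lambda$, the state $\sigma_\Lambda=\sigma|_{\cA_\Lambda}\otimes\omega|_{\cA_{\Lambda^c}}$ arises from $\omega$ by a channel on $\Lambda$. It is therefore a finite sum of vector functionals with vectors in $\cA_\Lambda\Omega$. For an annihilator $S$, the difference $\sigma_\Lambda(S_x)-1_\Lambda(x)\sigma(S)$ decays rapidly with the distance from $x$ to $\partial\Lambda$. So
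\[
\sum_x\sigma_\Lambda(S_x)=|\Lambda|\sigma(S)+o(|\Lambda|).
\]
Applying this to $S$ and to $K_0$, we get $e(\sigma)\ge0$ from $H\ge0$, and \eqref{dom} from \eqref{peierls}.

If $e(\sigma)=0$, then $\sigma$ vanishes on self-adjoint annihilators. In particular $\sigma(K_x^2)=0$, so $\sigma([h,Y])=\sigma([K,Y])=0$ for all $Y\in\cA_\infty$. For self-adjoint $A$, \eqref{filter} now gives $\sigma(A)=\sigma(\tau_fA)=\omega(A)$.
\end{proof}

From now on assume the hypotheses of Proposition~\ref{pinv}. Let $\gamma$ be the gap, and let $\cN$ be the set of annihilators of $\omega$. It is a closed left ideal of $\cA_\infty$, invariant under $\tau_t$ and $[h,\cdot]$.

\begin{lem}[Cooling inequality]\label{cool}
There are a bounded set $\mathfrak B\subset\cN$ and $c>0$ such that for every TI state $\sigma$, some $A\in\mathfrak B$ satisfies
\[
\re\sigma(A^*[h,A])\le-c\,e(\sigma).
\]
\end{lem}
\begin{proof}
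Let $(A^j)_{j\ge1}$ be dense in $\cN$. The set $\mathfrak B_m=\{\tau_t(A^j):j\le m,\ 0\le t\le m\}$ is bounded in $\cA_\infty$. If the lemma fails, there are TI states $\sigma_m$, with $e_m=e(\sigma_m)$, such that
\begin{equation}\label{meta}
\re\sigma_m(A^*[h,A])>-e_m/m\qquad(A\in\mathfrak B_m).
\end{equation}
Here $e_m>0$, since otherwise $\sigma_m=\omega$ and both sides vanish.

\emph{Step 1: a limiting representation.} Fix a free ultrafilter. For $A,B\in\cN$ define
\[
(A,B)=\lim_m\frac1{m\,e_m}\int_0^m\sigma_m(\tau_t(A^*B))\,dt .
\]
By Lemma~\ref{dens} and the Schwarz inequality,
\[
|\sigma_m(\tau_t(A^*B))|\le C\|A\|_k\|B\|_k\,e_m
\]
uniformly in $t$. So $(\cdot,\cdot)$ is a continuous positive semidefinite form on $\cN$, and it is $\tau$-invariant because of the time average. Let $\cK$ be the associated Hilbert space and $J:\cN\to\cK$ the canonical map, which is continuous and has dense range.

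The space $\cK$ is nonzero. Indeed $|K_0|^{1/2}\in\cN$ by Lemma~\ref{root}, and $\|J(|K_0|^{1/2})\|\ge1$ because $|K_0|\ge K_0$.

The formula $\pi(X)J(A)=J(XA)$ defines a unital $*$-representation of $\cA_\infty$ with $\|\pi(X)\|\le\|X\|$, which extends to $\cA$. The formula $e^{itL}J(A)=J(\tau_tA)$ defines a strongly continuous unitary group implementing $\tau$. The dense invariant subspace $J(\cN)$ is a core for $L$, and $LJ(A)=J([h,A])$. By \eqref{meta}, $\ip{J(A^j)}{LJ(A^j)}\ge0$ for every $j$. By continuity the same holds for all $A\in\cN$. Hence $L\ge0$.

\emph{Step 2: it cannot be the vacuum sector.} Since $h$ has a single sector, we may write $\cK=\cH\otimes\cM$ and $\pi=\pi_\omega\otimes1$. By irreducibility, $e^{itL}$ is the tensor product of $e^{itH}$ with a unitary on $\cM$. So the nonzero projection $\Pi=\vac\otimes1$ commutes with $L$.

Let $S\in\cN$ be self-adjoint. By Lemma~\ref{root}, $S=R_+^2-R_-^2$ with self-adjoint $R_\pm\in\cN$. Since $\Pi\pi(R_\pm)=0$,
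\[
\Pi J(S)=\Pi\pi(R_+)J(R_+)-\Pi\pi(R_-)J(R_-)=0 .
\]
Taking real and imaginary parts, $\Pi J(B)=0$ whenever $B$ and $B^*$ both lie in $\cN$.

Now let $A\in\cN$ be arbitrary, let $\hat g\in C_c^\infty((-\gamma,\infty))$, and put $B=\tau_g(A)\in\cN$. The vector $A^*\Omega$ is orthogonal to $\Omega$, and $\hat g(-H)$ vanishes on $\Omega^\perp$. Hence $B^*\Omega=\hat g(-H)^*A^*\Omega=0$. We conclude that
\[
\hat g(L)\Pi J(A)=\Pi J(B)=0 .
\]
As $L\ge0$, we can let $\hat g(L)$ tend strongly to $1$. Thus $\Pi J(A)=0$ for all $A\in\cN$. This forces $\Pi=0$, a contradiction.
\end{proof}

\begin{lem}\label{approx}
There is $\kappa<1$ such that for every $m\ge1$ the following exist:
\begin{itemize}
\item a spin system $\cB_m$ with an on-site $G$-action, and a TI symmetric state $\rho_m$ on it;
\item a TI symmetric pure product state $\varphi$ on $\cA\otimes\cB_m$;
\item a covariant LGA $\alpha_m$, generated in time $O(m)$ by interactions bounded uniformly in $m$.
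\end{itemize}
They can be chosen so that $\Psi_m=\varphi\circ\alpha_m$ satisfies, with $C$ independent of $m$,
\begin{equation}\label{decouple}
|\Psi_m(X)-(\omega\otimes\rho_m)(X)|\le C\kappa^{m/4}\|X\|_{2d+2},\qquad X\in(\cA\otimes\cB_m)_\infty .
\end{equation}
\end{lem}
\begin{proof}
Let $\cB_0$ be a copy of $\cA$ carrying the conjugate action. Let $\Psi_0$ be the product of the on-site maximally entangled states, which is symmetric.

Suppose $\Psi_j$ has been constructed. Let $\sigma_j$ be its restriction to $\cA$, put $e_j=e(\sigma_j)$, and choose $A\in\mathfrak B$ for $\sigma_j$ by Lemma~\ref{cool}. We obtain $\cB_{j+1}$ by adding a layer with on-site space $\mathbb C|0\rangle\oplus\ell^2(G)$, in the product state $\chi$ with vector $|0\rangle$. The group fixes $|0\rangle$, permutes the basis vectors $|g\rangle$, and acts antilinearly when $T_g$ does. Put $A^g=T_gA\in\cN$ and
\[
Y=i\sum_{g\in G}\Big(A^g\otimes|g\rangle\langle0|-(A^g)^*\otimes|0\rangle\langle g|\Big).
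\]
The dynamics $\theta_s$ of the interaction $(Y_x)$ is covariant. We set $\Psi_{j+1}=(\Psi_j\otimes\chi)\circ\theta_s$, for a small $s$ to be fixed.

Each $Y_x$ annihilates $\omega\otimes\chi$. So $\Gamma_s=(\id\otimes\chi)\circ\theta_s$ maps self-adjoint annihilators of $\omega\otimes\chi$ to self-adjoint elements of $\cN$. Terms linear in some $Y_x$ have zero expectation in $\chi$. Taylor's formula therefore gives
\[
\Gamma_s(K_0)=K_0+s^2\sum_{x,g}\re\big((A^g_x)^*[K_0,A^g_x]\big)+s^3R .
\]
Here $R$ is a self-adjoint element of $\cN$, bounded in $\cA_\infty$ uniformly in $A\in\mathfrak B$ and $0<s\le1$. Since $\sigma_j$ is TI and symmetric, the sum has expectation $|G|\re\sigma_j(A^*[h,A])$. By \eqref{dom}, $|\sigma_j(R)|\le Ce_j$. Thus
\[
e_{j+1}\le(1-cs^2+Cs^3)\,e_j .
\]
Fix $s$ so that this factor is at most some $\kappa\in(0,1)$. Then $e_j\le e_0\kappa^j$.

Let $\Psi(t)=(\Psi_j\otimes\chi)\circ\theta_t$ for $0\le t\le s$. By \eqref{dom},
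\[
\Psi(t)(Y_x^2)=\sigma_j(\Gamma_t(Y^2))\le Ce_j .
\]
The Schwarz inequality and Lemma~\ref{loc}(a) give two bounds on each commutator:
\[
|\Psi(t)([Y_x,X])|\le C\|X\|_{2d+2}\min\big\{e_j^{1/2},\,(1+|x|)^{-2d-2}\big\}.
\]
Bounding the minimum by the geometric mean, summing over $x$ and integrating over $t$, we get
\[
|\Psi_{j+1}(X)-(\Psi_j\otimes\chi)(X)|\le Ce_j^{1/4}\|X\|_{2d+2}.
\]
So the restrictions of the $\Psi_j$ to $\cA\otimes\cB_m$ converge as $j\to\infty$, and the limit differs from $\Psi_m$ by at most the right side of \eqref{decouple}. Its restriction to $\cA$ has $e=0$, and hence equals $\omega$. Since $\omega$ is pure, the limit has the form $\omega\otimes\rho_m$.
\end{proof}

It remains to remove the error in \eqref{decouple} without adding further layers. We suppress the index $m$ and write $\cB,\rho,\Psi$. A number or operator depending on $m$ is \emph{moderate} if each of its norms $\|\cdot\|_k$ grows at most polynomially in $m$. It is \emph{negligible} if each of these norms is $O(m^{-\infty})$.

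The constants in Appendix~\ref{app:loc} do not depend on the on-site dimension. Hence products, square roots, slice maps and $\alpha_m^{\pm1}$ preserve moderateness, and $\alpha_m^{\pm1}$ preserves negligibility. By interpolation, a moderate operator with operator norm $O(m^{-\infty})$ is negligible. By \eqref{decouple}, $\Psi$ and $\omega\otimes\rho$ agree on moderate operators up to negligible errors.

Let $X\ge0$ be moderate, with $\Psi(X)$ negligible. Using Lemma~\ref{prod}(b), put
\begin{equation}\label{tilde}
\tilde X=Z^*Z,\qquad Z=\alpha_m^{-1}\big(\alpha_m(X^{1/2})^\flat\big).
\end{equation}
Then $\tilde X$ is a positive annihilator of $\Psi$, and $X-\tilde X$ is negligible. If $X$ is symmetric, so is $\tilde X$.

Let $n_0$ be the projection onto the complement of the vector of $\varphi$ at the origin, and define
\[
N=\alpha_m^{-1}(n_0),\qquad P=(\id\otimes\rho)(N)\in\cA,\qquad Q=(\omega\otimes\id)(N)\in\cB .
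\]
These operators are positive, symmetric and moderate. Up to negligible errors, $\Psi(P)$ and $\Psi(Q)$ both equal $(\omega\otimes\rho)(N)$, and hence $\Psi(N)=0$. So $\tilde P$ and $\tilde Q$ are defined.

\begin{lem}\label{twocopy}
There is $q$ such that, for large $m$, in the GNS representation of $\Psi$,
\[
\sum_xN_x\le m^q\sum_x(\tilde P_x+\tilde Q_x).
\]
\end{lem}
\begin{proof}
Take a second copy $\cA'\otimes\cB'$ of $\cA\otimes\cB$. Let $\Psi^\times$ be the product of $\Psi$ on $\cA\otimes\cB'$ and $\Psi$ on $\cA'\otimes\cB$. It is obtained from a product state by two copies of $\alpha_m$. The corresponding projections are $N_y^{\cA\cB'}$ and $N_y^{\cA'\cB}$.

The restriction of $\Psi^\times$ to $\cA\otimes\cB$ is the product of the marginals of $\Psi$. Replacing the first marginal by $\omega$, we see that $\Psi^\times(N)$ equals $\Psi(Q)$ up to a negligible error. So it is negligible. The construction \eqref{tilde} for $\Psi^\times$, followed by Lemma~\ref{prod}(a), gives
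\[
N\le\sum_yw(y)\big(N_y^{\cA\cB'}+N_y^{\cA'\cB}\big)+\eta .
\]
Here $\eta$ is a negligible number, $w\ge0$, and $\sup_y(1+|y|)^jw(y)$ is moderate for every $j$.

Apply the state $\omega\otimes\rho$ to the factor $\cA'\otimes\cB'$. The two projections become $P_y$ and $Q_y$. Therefore
\[
S=\sum_yw(y)(\tilde P_y+\tilde Q_y)-N
\]
is a moderate self-adjoint annihilator of $\Psi$ that is bounded below by a negligible number. Its negative part $S_-$ is a moderate annihilator by Lemma~\ref{root}, and has operator norm $O(m^{-\infty})$. So $S_-$ is negligible. By \eqref{prodP}, $\sum_x(S_-)_x\le\frac12\sum_xN_x$ for large $m$. Summing the translates of $S\ge-S_-$ gives
\[
\tfrac12\sum_xN_x\le\Big(\sum_yw(y)\Big)\sum_x(\tilde P_x+\tilde Q_x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{pinv}]
For $\mu>0$ consider the TI symmetric interactions given by
\[
a_0=|K_0|+\mu P\ \text{ on }\cA,\qquad b_0=a_0+\mu Q\ \text{ on }\cA\otimes\cB .
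\]
We view $a$ as a perturbation of an interaction with ground state $\omega$, and $b$ as a perturbation of an interaction with ground state $\Psi$.

The $|K_x|$ are positive annihilators and $\sum_x|K_x|\ge H$. So $\omega$ is a gapped ground state of the fixed interaction $(|K_x|)$, and it satisfies the Peierls condition. Since $P$ is moderate, we may take $\mu=m^{-\ell}$ with $\ell$ fixed, and so large that Proposition~\ref{pstab} applies to the perturbation $\mu P$ for large $m$. Then $a$ has a gapped ground state $\omega_1=\omega\circ\alpha'$ satisfying the Peierls condition, with $\alpha'$ covariant. By Lemma~\ref{dens}, $\omega_1$ is the only TI state minimizing the expectation of $a_0$.

Next, $\Psi(|K_0|)$ is negligible, so we can define
\[
u_0=\widetilde{|K_0|}+\mu(\tilde P+\tilde Q).
\]
This is a moderate, symmetric, positive annihilator of $\Psi$. By Lemma~\ref{twocopy}, $\sum_xu_x\ge m^{-\ell-q}\sum_xN_x$. By \eqref{prodP} and Lemma~\ref{loc}(b), $\Psi$ is a ground state of $u$ with moderate inverse gap and with Peierls constants $(d+2,M)$ for a moderate $M$. Since $b_0-u_0$ is negligible, Proposition~\ref{pstab} applies when $m$ is large. Fix such an $m$. Then $b$ has a gapped ground state $\Psi'=\Psi\circ\alpha''$ satisfying the Peierls condition, with $\alpha''$ covariant. By Lemma~\ref{dens}, $\Psi'$ is the only TI state minimizing the expectation of $b_0$.

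But $b_0$ is the sum of an operator in $\cA$ and an operator in $\cB$. Let $\omega'$ be the restriction of $\Psi'$ to $\cB$. Then $(\omega_1\otimes\omega')(b_0)\le\Psi'(b_0)$, and so $\Psi'=\omega_1\otimes\omega'$. Therefore
\[
\omega\otimes\omega'=\varphi\circ\alpha_m\circ\alpha''\circ\big((\alpha')^{-1}\otimes\id\big).\qedhere
\]
\end{proof}

\section{Proof of Proposition \ref{pconv} and Theorems \ref{main} and \ref{parent}}\label{sec:conv}
Let $\Psi=\omega\otimes\omega'=\varphi\circ\alpha$. Translation invariance is not assumed here. With $n_x$ as in Lemma~\ref{prod}, put $N_x=\alpha^{-1}(n_x)$ and $P_x=(\id\otimes\omega')(N_x)$. The $P_x$ form an interaction consisting of positive annihilators of $\omega$. A state in which $\sum_xn_x$ has finite expectation is normal with respect to $\varphi$. Applying this to $(\rho\otimes\omega')\circ\alpha^{-1}$, we get
\begin{equation}\label{normal}
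\sum_x\rho(P_x)<\infty\quad\Longrightarrow\quad\rho\text{ is normal with respect to }\omega .
\end{equation}
The next proof resets regions to the ground state in the disentangled frame, a device from \cite{BDDF}.

\begin{proof}[Proof of Proposition \ref{pconv}]
Let $(\pi,L)$ be a positive energy representation with $L\ge0$. Let $\xi$ be a unit vector in the domain of $L$, with state $\rho$ and energy $E$. Put $\hat\rho=\rho\otimes\omega'$ and $\nu_x=\hat\rho(N_x)=\rho(P_x)\in[0,1]$. Such vectors $\xi$ are dense, so by \eqref{normal} it suffices to prove $\sum_x\nu_x<\infty$.

In the notation of Lemma~\ref{prod}, let $\Gamma_\Lambda=\alpha^{-1}\circ\F_{\Lambda^c}\circ\alpha$. This channel resets $\Lambda$. Let $S$ be an interaction of annihilators of $\Psi$, and let $\Lambda$ be $B_r$ or its complement. We claim that
\begin{equation}\label{bdry}
\sum_x\big|\hat\rho(\Gamma_\Lambda S_x)-1_{\Lambda^c}(x)\hat\rho(S_x)\big|\le C\,b_r,\qquad b_r=\sum_y\frac{\nu_y}{(1+||y|-r|)^{d+3}},
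\end{equation}
with $C$ depending on $S$ but not on $r$. To see this, expand $\alpha(S_x)$ as in Lemma~\ref{prod} into annihilators supported in the balls $B_j(x)$. A term supported in $\Lambda$ is sent to zero, and a term supported in $\Lambda^c$ is unchanged. For a ball meeting both sets, the term and its image are self-adjoint annihilators on $B_j(x)$ of norm $O(j^{-\infty})$. They contribute at most $O(j^{-\infty})\sum_{y\in B_j(x)}\nu_y$, and each such $y$ has $||y|-r|\le2j+1$. Summing over $x$ and $j$ proves \eqref{bdry}.

We have $\Gamma_{B_r}(X)=\sum_iW_i^*XW_i$ with finitely many $W_i\in(\cA\otimes\cB)_\infty$. Use the positivity of $L\otimes1$ on the vectors $W_i(\xi\otimes\Omega')$, where $\Omega'$ is the GNS vector of $\omega'$. With $K$ as in \eqref{K}, this gives
\[
0\le E+\sum_i\hat\rho(W_i^*[K,W_i])=E+\sum_x\hat\rho(\Gamma_{B_r}K_x-K_x).
\]
By \eqref{bdry}, $\sum_{x\in B_r}\rho(K_x)\le E+Cb_r$.

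The state $\hat\rho\circ\Gamma_{B_r^c}$ is a finite sum of vector functionals with vectors in $(\cA\otimes\cB)_\infty(\Omega\otimes\Omega')$. So the Peierls inequality $\sum_xP_x\le C\sum_xK_x$ holds in it. Applying \eqref{bdry} to both sides and using the previous bound, we obtain
\[
\sum_{x\in B_r}\nu_x\le C(E+b_r).
\]

For $R\ge1$ let $g(r)=(1+r/R)^{-d-1}$. Then
\[
0\le g(r)-g(r+1)\le\frac{d+1}{R}\,g(r),\qquad g(r)\le g(|y|)(1+||y|-r|)^{d+1}.
\]
Multiply the last inequality by $g(r)-g(r+1)$ and sum over $r\ge0$. This gives
\[
\sum_xg(|x|)\nu_x\le CE+\frac CR\sum_xg(|x|)\nu_x ,
\]
and both sums are finite. For $R\ge2C$ they are at most $2CE$. Letting $R\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first observe that if $u$ has a ground state with gap at least $\gamma$ and a single sector, then $u+V$ has exactly one ground state whenever $\|V\|<\gamma/2$. Indeed, the GNS representation of a ground state of $u+V$ has positive energy for $u$. So it acts on $\cH\otimes\cM$, with Hamiltonian of the form $(H+V)\otimes1+1\otimes L'$. The cyclic vector lies at the bottom of the spectrum, and $H+V$ has a simple lowest eigenvalue. This determines the state.

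Proposition~\ref{pgap} shows that (i) implies (ii). Under (ii), the observation shows that $\omega$ is the only ground state, so it is TI and symmetric. Proposition~\ref{pinv} then gives (iii) and the last assertion.

Assume (iii). By Proposition~\ref{pstab}, for all small $v$ the interaction $h+v$ has an invertible ground state that satisfies the Peierls condition and has a gap bounded below uniformly in $v$. By Proposition~\ref{pconv}, $h+v$ has a single sector. The observation now gives (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{parent}]
One direction is contained in Theorem~\ref{main}. For the other, let $\omega$ be TI, symmetric and invertible, and let $P_y$ be as above. Transport Lemma~\ref{prod}(a) and \eqref{prodP} by $\alpha$, and take the expectation in $\omega'$. For every $x$ and every self-adjoint annihilator $S$ of $\omega$ this gives
\[
\pm S\le C\|S\|_{d+2,x}\sum_y(1+|y-x|)^{-d-1}P_y,\qquad\sum_yP_y\ge1-\vac .
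\]
Since $\omega$ is TI, both inequalities remain true with $P_y$ replaced by $\beta_{-z}(P_{y+z})$. Average over $z$ in growing cubes. Bounded subsets of $\cA_\infty$ are relatively compact, so along a subsequence the averages converge to $\beta_y(\bar P)$ for a positive annihilator $\bar P$. Both inequalities pass to the limit by dominated convergence. Hence $h_0=\sum_gT_g\bar P\ge\bar P$ satisfies (iii).
\end{proof}

\section{A unique gapped ground state that is not invertible}\label{sec:ex}
We show that uniqueness and a gap, without stability, are not enough. The idea is to let the anyons of the toric code \cite{Ki03} hop, so that they cannot stay localized in a ground state.

Place a qubit on each edge of $\Z^2$, and call vertices and plaquettes \emph{cells}. For a cell $c$, let $a_c$ be the projection onto the eigenvalue $-1$ of its star or plaquette operator. The toric code state $\omega_{\rm tc}$ is the only state in which all $a_c$ vanish \cite{AFH}. For adjacent cells $c,c'$ of the same type, let $F_{cc'}$ be the Pauli operator on their common edge that flips $a_c$ and $a_{c'}$. Define the projections
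\[
q_{cc'}=\tfrac12(a_c-a_{c'})^2(1-F_{cc'})\le a_c+a_{c'},
\]
and let $h$ be the TI finite range interaction with Hamiltonian $\sum a_c+\sum q_{cc'}$.

\begin{prop}
The state $\omega_{\rm tc}$ is the only ground state of $h$. It is gapped and not invertible.
\end{prop}
\begin{proof}
All terms are positive annihilators of $\omega_{\rm tc}$, and $\sum a_c\ge1-\vac$. So $\omega_{\rm tc}$ is a gapped ground state.

Let $\rho$ be any ground state. No local channel lowers its energy. Let $\nu_r$ be the expected number of excited cells in $B_r$. Consider the channel that measures the $a_c$ in $B_r$ and removes excitations in pairs by string operators, leaving at most one of each type. The terms it affects had energy at least $\nu_r$ before. Afterwards they have energy at most $5(2+\nu_{r+4}-\nu_r)$. So $\nu_r\ge20$ would imply $\nu_{r+4}\ge1.1\,\nu_r$. Iterating, this would contradict $\nu_r=O(r^2)$. Hence $\nu_\infty<\infty$, and the total energy $\nu_\infty+\sum\rho(q_{cc'})$ is finite.

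Let $\mathsf p\le\nu_\infty$ be the expected number of cell types with an odd total number of excitations. After the channel above, spread each remaining excitation into a wave packet by a superposition of string operators. Use two disjoint squares of side $w$ in $B_r$, one for each type, and a normalized amplitude $g$ that vanishes at the boundary of the square. A square contains no excitation of the other type, so the strings in it are path independent. The hopping energy of a packet is therefore $\frac12\sum|g(c)-g(c')|^2$, which is $O(w^{-2})$ for smooth $g$. As $r\to\infty$, the new total energy is at most $\mathsf p+O(w^{-2})+o(1)$.

It follows that $\rho(q_{cc'})=0$ for all adjacent $c,c'$. On the GNS vector of $\rho$ we then have $a_c(1-a_{c'})=F_{cc'}a_{c'}(1-a_c)$, and so $\rho(a_c)=\rho(a_{c'})$. As $\nu_\infty<\infty$, all $\rho(a_c)$ vanish, and $\rho=\omega_{\rm tc}$.

Finally, let $\rho$ be the state with a single vertex excitation at the origin, created by a half-infinite string. The string can be deformed, so $\rho$ agrees with $\omega_{\rm tc}$ on every ball away from the origin. If $\omega_{\rm tc}$ were invertible, we would have $\rho(P_y)=O(|y|^{-\infty})$, and $\rho$ would be normal by \eqref{normal}. A normal state approaches $\omega_{\rm tc}$ in norm outside large boxes. But the product of the star operators in a large box is supported near its boundary, and has expectation $-1$ in $\rho$ and $+1$ in $\omega_{\rm tc}$.
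\end{proof}

\appendix
\section{Locality estimates}\label{app:loc}
The constants in this appendix depend only on $d$ and the indices displayed. In particular they do not depend on the on-site dimension. We use freely the elementary bounds
\[
\|AB\|_k\le C\|A\|_k\|B\|_k,\qquad\|A\|_k\le C\|A\|^{1/2}\|A\|_{2k}^{1/2},\qquad\|(\id\otimes\rho)X\|_k\le2\|X\|_k ,
\]
the last for any state $\rho$ on a second spin system.

\begin{lem}\label{loc}
\begin{enumerate}
\item[(a)] $\|[A,B]\|_{k,x}\le C(1+|x-y|)^{-j}\|A\|_{k+j,x}\|B\|_{k+j,y}$. In particular, $[u,\cdot]$ is continuous on $\cA_\infty$.
\item[(b)] For each $k$ there is $p$ such that an LGA generated by $u(s)$, $0\le s\le T$, satisfies
\[
\|\alpha^{\pm1}(A)\|_{k,x}\le C\Big(1+T\sup_s\|u(s)\|_p\Big)^p\|A\|_{k,x}.
\]
\item[(c)] If a sequence of generators is bounded in every norm and converges for each $x$ and $s$, then the LGAs converge pointwise on $\cA_\infty$.
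\end{enumerate}
\end{lem}

Parts (a) and (b) are in \cite[Section~2]{BTW}, where they are stated for fermions and noted to hold for spin systems. To put our interactions in the form used there, expand $u_x$ telescopically in the $\E_{B_r(x)}u_x$. The form of (b) given here follows by rescaling time. The proofs use only conditional expectations and Lieb--Robinson bounds, and these do not involve the on-site dimension. Part (c) follows from Duhamel's formula, parts (a) and (b), and interpolation.

\begin{lem}\label{root}
If $A\in\cA_\infty$ is positive, then $\|A^{1/2}\|_k\le C\|A\|_{2k}^{1/2}$. If $S\in\cA_\infty$ is self-adjoint, then $\|\,|S|\,\|_k\le C\|S\|_{2k}$. If $S$ is a self-adjoint annihilator of a state, then so are $|S|$, $S_\pm=(|S|\pm S)/2$ and their square roots.
\end{lem}
\begin{proof}
Operator monotonicity of the square root gives
\[
\|A^{1/2}-(\E_{B_r}A)^{1/2}\|\le\|A-\E_{B_r}A\|^{1/2},
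\]
and $(\E_{B_r}A)^{1/2}\in\cA_{B_r}$. This proves the first claim. The second follows from $|S|=(S^2)^{1/2}$. Finally, a continuous function of $S$ that vanishes at $0$ annihilates the kernel of $S$.
\end{proof}

Let $\varphi$ be a pure product state, and let $n_x$ be the projection onto the complement of its vector at $x$. Let $\F_\Lambda:\cA\to\cA_\Lambda$ be the map that takes the expectation in $\varphi$ on $\Lambda^c$. Given $A\in\cA_\infty$ and $x$, put
\[
A^{(0)}=\F_{\{x\}}A,\qquad A^{(r)}=\F_{B_r(x)}A-\F_{B_{r-1}(x)}A\quad(r\ge1).
\]
Then $A=\sum_rA^{(r)}$ and $\|A^{(r)}\|\le C\|A\|_{k,x}(1+r)^{-k}$.

\begin{lem}\label{prod}
\begin{enumerate}
\item[(a)] If $A$ is a self-adjoint annihilator of $\varphi$, then so is each $A^{(r)}$. Moreover $\pm A\le\sum_yw(y)n_y$, where
\[
0\le w(y)\le C\|A\|_{j+1,x}(1+|y-x|)^{-j}\qquad\text{for all }j\ge1 .
\]
\item[(b)] There is a linear map $A\mapsto A^\flat$ into the annihilators of $\varphi$ with
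\[
\|A-A^\flat\|_k\le C\varphi(A^*A)^{1/4}\|A\|_{2k+4}^{1/2}.
\]
It commutes with every on-site symmetry that fixes $\varphi$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Omega$ be the GNS vector of $\varphi$. The vector $\F_\Lambda(A)\Omega$ is the orthogonal projection of $A\Omega$ onto $\cA_\Lambda\Omega$. So $\|A^{(r)}\Omega\|\le2\|A\Omega\|$. Let $\Pi_r=\prod_{y\in B_r(x)}(1-n_y)$, which has rank one in $\cA_{B_r(x)}$. Then $\|A^{(r)}\Pi_r\|=\|A^{(r)}\Omega\|$.

In (a) we get $A^{(r)}\Pi_r=0$, whence
\[
\pm A^{(r)}\le\|A^{(r)}\|(1-\Pi_r)\le\|A^{(r)}\|\sum_{y\in B_r(x)}n_y .
\]
Take $w(y)=\sum_{r\ge|y-x|}\|A^{(r)}\|$.

For (b), take $x=0$ and $A^\flat=A-\sum_rA^{(r)}\Pi_r$. Bound $\|A^{(r)}\Pi_r\|$ by the geometric mean of $2\|A\Omega\|$ and $C\|A\|_{2k+4}(1+r)^{-2k-4}$. Then use $\|X\|_k\le3(1+r)^k\|X\|$ for $X\in\cA_{B_r}$, and sum over $r$.
\end{proof}

In particular, for every interaction $S$ of annihilators of $\varphi$,
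\begin{equation}\label{prodP}
\pm\sum_xS_x\le C\|S\|_{d+2}\sum_xn_x,\qquad\text{and}\qquad\sum_xn_x\ge1-\vac .
\end{equation}

\section{Proof of Proposition \ref{pstab}}\label{app:stab}
We follow the method of \cite{BHM,BH}, keeping track of the polynomial dependence on $M$.

Put $\gamma=1/(3M)$. Choose $f$ and $W$ in \eqref{filter} by rescaling the functions chosen for $\gamma=1$. Let $\tau^s$ be the dynamics of $u+sv$, for $0\le s\le1$. Let $\alpha_s$ be the path of LGAs generated by $-D(s)$, where $D_x(s)=\tau^s_W(v_x)$. Define
\[
w_x(s)=\int_0^s\Big(\alpha_r\tau_f^r(v_x)-\omega\big(\alpha_r\tau_f^r(v_x)\big)\Big)dr .
\]
If $u$ and $v$ are TI and symmetric, then $\alpha_s$ is covariant, because $W$ is odd.

By Lemma~\ref{loc}(b), for each $j$ the $j$-norms of $\tau^s_W(v_x)$ and $\tau_f^s(v_x)$ are at most $CM^{p_j}\|v\|_j$, provided that $p$ is large enough in terms of $j$. Here $p_j$ depends only on $j$ and $d$. Since $M\ge2$, we can thus choose $p=p(k,d)$ so that, first, $\|\alpha_s^{\pm1}(A)\|_{k,x}\le C\|A\|_{k,x}$, and second,
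\begin{equation}\label{wsmall}
\|w(s)\|_k\le\frac1{2M}.
\end{equation}
We claim that, with $\alpha=\alpha_1$ and $w=w(1)$,
\begin{equation}\label{claim}
w_x\Omega=0\quad\text{and}\quad\alpha([u+v,A])=[u+w,\alpha(A)]\qquad(x\in\Z^d,\ A\in\cA_\infty).
\end{equation}
Given the claim, the Hamiltonian of $u+v$ in the representation $\pi_\omega\circ\alpha$ is $H+\sum_xw_x$. By \eqref{peierls} and \eqref{wsmall}, it is at least $H/2$. So $\omega\circ\alpha$ is a ground state with gap at least $1/(2M)$. It satisfies the Peierls condition because $\alpha$ maps its annihilators to annihilators of $\omega$.

To prove \eqref{claim}, suppose first that only finitely many $v_x$ are nonzero, and put $V=\sum_xv_x$. Then $\alpha_s(A)=U_s^*AU_s$, where $U_s\in\cA_\infty$ solves $U_s'=i\tau_W^s(V)U_s$ with $U_0=1$. The operator $H_s=U_s^*(H+sV)U_s$ is a bounded perturbation of $H$. By \eqref{filter},
\[
\frac{d}{ds}H_s=\alpha_s\big(V+i[u+sv,\tau_W^s(V)]\big)=\alpha_s\tau_f^s(V).
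\]
Thus $H_s=H+\sum_xw_x(s)+c(s)$ for a real number $c(s)$. This gives the second identity in \eqref{claim}.

Suppose that for all $r\le s$ the operator $H+rV$ has a simple lowest eigenvalue with a gap of at least $\gamma$ above it. Then its lowest eigenvector is an eigenvector of each $\tau_f^r(v_x)$. So $dH_r/dr$ commutes with the lowest eigenprojection of $H_r$. By first order perturbation theory this projection is constant, and hence equals $\vac$. It follows that $w_x(s)\Omega=0$. Now \eqref{peierls} and \eqref{wsmall} give $H_s-c(s)\ge H/2$. So the gap at $s$ is in fact at least $1/(2M)$, which exceeds $\gamma$. The gap depends continuously on $s$, so the supposition holds up to $s=1$. This proves \eqref{claim} for finitely supported $v$.

For general $v$, apply the above to its restrictions to growing cubes. By Lemma~\ref{loc}(c), the corresponding $D_x(s)$, $\alpha_s(A)$ and $w_x$ converge in $\cA_\infty$, with uniform bounds. Hence \eqref{claim} passes to the limit. \qed

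\end{document}
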